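\documentclass[11pt]{amsart}
\usepackage{amssymb,enumerate}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}
\newtheorem{corollary}{Corollary}
\newtheorem{definition}{Definition}
\newtheorem{problem}{Problem}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\PP}{\mathbb P}
\newcommand{\cN}{\mathcal N}
\newcommand{\cF}{\mathcal F}
\newcommand{\cR}{\mathcal R}
\newcommand{\fg}{\mathfrak g}
\newcommand{\spn}{\operatorname{span}}
\newcommand{\sgn}{\operatorname{sgn}}

\begin{document}

\title[Bodies with congruent projections]{On bodies with congruent projections of dimension at least three}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{Geometric tomography, congruent projections, Nakajima--S\"uss problem}

\begin{abstract}
Let $3\le k\le n-1$. We determine all pairs of convex bodies $K,L$ in $\R^n$ whose projections onto every $k$ dimensional subspace are congruent. Either $L$ is a translate of $\pm K$, or the bodies are mirror images of an explicit kind, built from a quadratic form as in Zhang's counterexample. In particular, $K$ and $L$ are congruent. Nothing is assumed about smoothness, symmetries or diameters. We deduce the same classification for central sections of convex bodies that differ by orthogonal maps.
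\end{abstract}

\maketitle

\section{Introduction}

We are concerned with two questions from Gardner's book \cite[Problems 3.2 and 7.3]{Ga}. The first goes back to work of Nakajima and S\"uss in 1932.

\begin{problem}\label{p1}
Let $2\le k\le n-1$. If two convex bodies $K,L\subset\R^n$ have congruent projections $K|H$, $L|H$ onto each $k$ dimensional subspace $H$, must $L$ be a translate of $K$ or of $-K$?
\end{problem}

\begin{problem}\label{p2}
Does this conclusion hold for star bodies whose sections $K\cap H$, $L\cap H$ are congruent for each such $H$?
\end{problem}

A congruence is an orthogonal map of $H$ followed by a translation. It is direct if the orthogonal map is a rotation.

Problem \ref{p1} has a positive answer for centrally symmetric bodies and when all the congruences are translations (see \cite[Chapter 3]{Ga}), and for polytopes \cite{MR}. For $k=2$ and direct congruence, Golubyatnikov \cite{Go} treated projections without rotational symmetries, and Ryabogin \cite{R} treated rotations about the origin. Alfonseca, Cordier and Ryabogin \cite{ACR1,ACR2} studied direct congruence for $k=3,4$, for bodies with countably many diameters whose projections lack certain symmetries.

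In general the answer to both problems is negative. Zhang \cite{Zh} obtained counterexamples by perturbing an ellipsoid near the ends of its longest and shortest axes. His bodies are mirror images, and he asked, in the setting of sections, whether the two bodies always differ by a reflection. So it remained to find all the counterexamples, and to decide whether congruent projections force the bodies to be congruent. We do both for every $k\ge3$.

\subsection{Results about congruent projections}

\begin{definition}\label{d1}
Two functions $f,g$ on $S^{n-1}$ form a quadratic pair if, in some orthonormal coordinates,
\begin{align*}
f(y)&=F(q(y))+F_1(q(y))\sgn y_1+F_n(q(y))\sgn y_n,\\
g(y)&=F(q(y))-F_1(q(y))\sgn y_1+F_n(q(y))\sgn y_n.
\end{align*}
Here $q(y)=\sum\lambda_iy_i^2$ with $\lambda_1>\lambda_2\ge\dots\ge\lambda_{n-1}>\lambda_n$. The functions $F,F_1,F_n$ are continuous on $[\lambda_n,\lambda_1]$, $F_1$ vanishes on $[\lambda_n,\lambda_2]$, $F_n$ vanishes on $[\lambda_{n-1},\lambda_1]$, and $F_1,F_n\not\equiv0$.
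\end{definition}

\begin{theorem}\label{t1}
Let $3\le k\le n-1$, and let $K,L$ be convex bodies in $\R^n$. Their projections onto every $k$ dimensional subspace are congruent if and only if
\begin{enumerate}[(i)]
\item $L$ is a translate of $K$ or of $-K$, or
\item the support functions of suitable translates of $K$ and $L$ form a quadratic pair.
\end{enumerate}
In case (ii) the projections are directly congruent.
\end{theorem}

The sufficiency of (ii) is essentially Zhang's construction. The new statement is that there are no other examples.

\begin{corollary}\label{c1}
If $3\le k\le n-1$ and the $k$ dimensional projections of $K$ and $L$ are congruent, then $L$ is a translate of $K$, of $-K$, or of the reflection of $K$ in a hyperplane.
\end{corollary}

\begin{corollary}\label{c2}
For $k\ge3$, Problem \ref{p1} has a positive answer if $K$ has no hyperplane of symmetry, or if a single $k$ dimensional projection of $K$ has none, or if the support function of $K$ is real analytic on the sphere.
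\end{corollary}

\subsection{Results about congruent sections}

\begin{theorem}\label{t2}
Let $3\le k\le n-1$, and let the convex bodies $K,L\subset\R^n$ contain the origin in their interiors. Their sections by every $k$ dimensional subspace differ by an orthogonal map if and only if $L=\pm K$ or their radial functions form a quadratic pair.
\end{theorem}

We do not treat $k=2$, or Problem \ref{p2} with translations. Also, we use all subspaces, while \cite{ACR1,ACR2} use only those containing a diameter, so their theorems are not special cases of ours.

The proof starts by differentiating the congruence with respect to the subspace, as Ivanov, Mamaev and Nordskova \cite{IMN} did in Banach's isometric subspace problem. A Lipschitz choice of such maps from finitely many moments appears in the solution of that problem by Lu and Yang \cite{LY}. We read the differentiated equation as an eigenvector equation, which forces certain polar curves to be rational normal curves. This produces the quadratic form. Much of the remaining work concerns the translations, which can create unexpected symmetries of planar projections \cite{MRS}.

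Section \ref{s2} collects notation and classical facts. Section \ref{s3} solves the underlying functional equation. The results on projections are deduced in Section \ref{s4}, and Theorem \ref{t2} in Section \ref{s5}.

\section{Notation and auxiliary definitions}\label{s2}

Throughout, $n\ge4$. The product $x\cdot y$ is extended bilinearly to $\C^n$, and $y$ is \emph{null} if $|y|^2:=y\cdot y=0$. A real subspace and its complexification have the same name. For $w\in S^{n-1}$ we put $H=w^\perp$ and write $N=N_H+N_ww$. For a matrix $Q$, $Q_H$ is its compression to $H$. The even and odd parts of $f$ are $f_e,f_o$. For $\xi\in\mathfrak{so}(n)$ we put $\xi f(y)=\nabla f(y)\cdot\xi y$.

We identify hyperplanes with their unit normals. For $O\subset S^{n-1}$ let
\[
\Omega(O)=\bigcup_{w\in O}w^\perp\setminus\{0\}.
\]
Cones are symmetric under $y\mapsto-y$. A point is \emph{general} if it avoids countably many proper algebraic sets determined by the data. A real rational function that is bounded on an open set has real poles of codimension at least two there.

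We use the following classical facts.
\begin{enumerate}[(F1)]
\item The Funk transform $\cR$, the average over $S^{n-1}\cap w^\perp$, is injective on even distributions and bijective on even smooth functions. It maps $L^2$ into $W^{(n-2)/2,2}\subset W^{1,2}$ \cite{St}.
\item The gradient of a convex function is continuous on the set where it exists, and the complement of that set has $\sigma$-finite $(n-1)$ dimensional measure \cite{Sch}.
\item For a compact linear group, invariant polynomials separate orbits, and the stabilizers of points near $x$ are conjugate to subgroups of the stabilizer of $x$. The principal points form a dense open set. Their stabilizers are conjugate and act trivially on the normal spaces of the orbits \cite{Br}.
\item A semialgebraic family of nonempty sets has a semialgebraic selection, which is smooth on the strata of a finite stratification \cite{BCR}.
\item Let $\Gamma$ be an irreducible complex projective variety of positive dimension and $H$ a general hyperplane. Then $\Gamma\cap H$ spans $\spn\Gamma\cap H$. It is irreducible if $\dim\Gamma\ge2$, and in linear general position in its span if $\dim\Gamma=1$. An irreducible curve of degree $m$ spanning $\PP^m$ is a rational normal curve. The span of a divisor of degree $j\le m$ on it is a $\PP^{j-1}$ that cuts out exactly this divisor \cite{ACGH,Ha}.
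\item (Hilbert--Mumford.) If all $O(k,\C)$-invariants of positive degree vanish at a form, then all its monomials have positive weight for some one parameter subgroup of $SO(k,\C)$, in coordinates diagonalizing this subgroup \cite{MFK}.
\item If the second fundamental form of a hypersurface of the sphere has constant rank, a great circle tangent to its kernel lies locally in the hypersurface, and the unit normal is constant along it \cite{CK}.
\end{enumerate}

\begin{definition}
A field is a rational map $\cN$, defined over $\R$, from $\PP^{n-1}$ to a Grassmannian of subspaces of $\C^n\oplus\C$, such that $(y,0)\in\cN(y)$. Its rank is $\dim\cN(y)$. A support function $f$ obeys $\cN$ on an open cone if $(\nabla f(y),1)\in\cN(y)$ almost everywhere on it.
\end{definition}

On each open cone $f$ obeys a smallest field. By (F2), a field obeyed on a dense open subcone is obeyed on the whole cone. The \emph{germ} of $f$ at $y$ is the smallest field obeyed on some conic neighborhood of $y$. Germs at nearby points are contained in it, so the germ is locally constant on a dense open set.

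A \emph{foliation} is a real rational family of subspaces $\cF(y)\subset\C^n$ with $y\in\cF(y)$ and $\cF^\perp$ involutive. Its rank is $\dim\cF(y)$, and its leaves are the integral manifolds of $\cF^\perp$. A \emph{first integral} is a function whose gradient lies in $\cF$. If $\cN$ is the smallest field obeyed by $f$ on a cone, then
\[
\cN_0(y)=\{N:(N,0)\in\cN(y)\}
\]
is a foliation. Indeed, if $X_if=R_i$ for polynomial vector fields $X_i$ and polynomials $R_i$, then $[X_1,X_2]f=X_1R_2-X_2R_1$ as distributions, hence almost everywhere.

\section{A result about a functional equation on $S^{n-1}$}\label{s3}

\begin{proposition}\label{prop}
Let $f,g$ be support functions of convex bodies in $\R^n$, $n\ge4$. Suppose that for every $w\in S^{n-1}$ there are $A=A_w\in O(H)$ and $a=a_w\in H$ with
\begin{equation}\label{main}
f(y)=g(Ay)+a\cdot y\qquad\forall y\in H.
\end{equation}
Then $f_e=g_e$. If neither of the functions $u_\pm=f_o\pm g_o$ is linear, then $f$ and $g$ form a quadratic pair after linear functions are subtracted from them.
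\end{proposition}

Averaging \eqref{main} gives $\cR f=\cR g$, so $f_e=g_e$. From now on neither $u_+$ nor $u_-$ is linear. We extend $A$ by $Aw=w$.

We may interchange $f$ and $g$. We may also \emph{change sign}, that is, replace $g(y)$ by $g(-y)$ and $A|_H$ by $-A|_H$. This interchanges $u_+$ and $u_-$.

\subsection{Auxiliary Lemmata}

Lemmata \ref{bad}--\ref{fields} attach a foliation to each small family of hyperplanes on which $A\ne\pm I$. Lemmata \ref{mult} and \ref{poles} show that it has rank at least two. Lemmata \ref{dich}--\ref{quad} show that its leaves are quadrics, and Lemma \ref{trans} removes the translations.

Call a subspace \emph{bad} if neither $u_+$ nor $u_-$ is linear on it. This is an open condition, and $A|_H\ne\pm I$ when $H$ is bad.

\begin{lemma}\label{bad}
There is a bad two dimensional subspace. Hence the bad hyperplanes cover $\R^n$.
\end{lemma}

\begin{proof}
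A function that is linear on all planes near a plane $E$ is linear near $E\setminus\{0\}$. Indeed, in an affine chart it is locally affine along an open set of directions, so it is locally a polynomial with zero Hessian.

Suppose that no plane is bad, and take a plane $E$ on which $u_+$ is not linear. Then $u_-$ is linear on all nearby planes, so it equals a linear function $\ell$ near $E\setminus\{0\}$. Choose $z$ with $u_-(z)\ne\ell(z)$. For $y\in E\setminus\{0\}$, $u_-$ is not linear on the planes near $\spn(y,z)$. So $u_+$ is linear on these planes, and hence near $y$. Thus $u_+$ is linear on $E$, a contradiction.
\end{proof}

\begin{lemma}\label{lip}
Every nonempty open subset of $S^{n-1}$ contains a ball on which $A_w$ and $a_w$ can be chosen Lipschitz.
\end{lemma}

\begin{proof}
Identify $w^\perp$ with $\R^{n-1}$ smoothly in $w$. Let $f_j(w)$, $g_j(w)$ list the spherical harmonics of $f|_H$, $g|_H$ of degrees $0,2,3,\dots,j$. They are Lipschitz in $w$.

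Choose $(w_0,j)$ so that the stabilizer of $f_j(w_0)$ has the least dimension, and then the fewest components. By (F3), for $w$ near $w_0$ the stabilizer of $f_j(w)$ fixes every $f_{j'}(w)$. Hence any orthogonal map matching $f_j(w)$ with $g_j(w)$ solves \eqref{main}.

By (F4), select such a map as a function of $(f_j,g_j)$ that is smooth on strata. A stratum of largest dimension among those visited near $w_0$ is visited on an open set of $w$. There $A_w$ is locally Lipschitz, and so is $a_w$.
\end{proof}

Call $w$ \emph{regular} if $f$ and $g$ are differentiable almost everywhere on $w^\perp$. By (F2) only countably many $w$ are not regular. Call $w$ \emph{typical} if it is regular and general, $A_w$ and $a_w$ are differentiable at $w$, and $w$ avoids the finitely many null sets discarded below.

For typical $w$ and $v\in H$ put $Z_v=A^{-1}\partial_{Av}A\in\mathfrak{so}(n)$. Differentiating $Aw=w$ gives $Z_vw=v-Av$. By \eqref{main},
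\begin{equation}\label{grad}
\nabla g(Ay)=A(\nabla f(y)-a)+\gamma w
\end{equation}
for a scalar $\gamma$ depending on $y\in H$. Differentiate \eqref{main} along a motion with $\dot w=Av$ and $\dot y=-(Av\cdot y)w$, and substitute \eqref{grad}. With $b_v=\partial_{Av}a+Z_va$, the result is
\[
\nabla f(y)\cdot Z_vy+b_v\cdot y=\gamma\,v\cdot y .
\]
Define $M(N,\tau)\in\operatorname{End}H$ by $v\cdot M(N,\tau)y=N\cdot Z_vy+\tau\,b_v\cdot y$, and put $M(N)=M(N,0)$. Then, for almost all $y\in H$,
\begin{equation}\label{eig}
M(\nabla f(y),1)y=\gamma y,\qquad M(y)y=0,\qquad M(w)=A^{-1}-I .
\end{equation}
The same computation applies to any Lipschitz pair of functions satisfying \eqref{main} with these maps $A_w$ and with $a=0$.

\begin{lemma}\label{sep}
Let $\varphi$ be a measurable homogeneous function near a point of $w_0^\perp\setminus\{0\}$. Suppose that for almost all $w$ near $w_0$ it agrees almost everywhere on $w^\perp$ with a rational function of degree at most $d$. Then near that point $\varphi$ agrees almost everywhere with a rational function.
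\end{lemma}

\begin{proof}
By Fubini's theorem, there is a box in an affine chart in which $\varphi$ is rational of degree at most $d$ on almost every coordinate line. Write the coordinates as $(t,z)$ with $t\in\R$. By induction on the number of variables, $\varphi(t_i,\cdot)$ is rational for almost every choice of $t_0,\dots,t_{2d}$.

Over $\R(z)$ there are polynomials $\alpha,\beta$ of degree at most $d$ in $t$, not both zero, such that $\alpha+\beta\varphi$ vanishes at each $t_i$. For almost all $z$ its numerator has degree at most $2d$ in $t$. Hence $\varphi=-\alpha/\beta$.
\end{proof}

A \emph{relation} on a regular hyperplane $H$ is a homogeneous polynomial map $P:\R^n\to\R^{n+1}$ such that $P(y)$ annihilates $(y,0)$ and $(\nabla f(y),1)$ for almost all $y\in H$.

\begin{lemma}\label{fields}
Every nonempty open subset of $S^{n-1}$ contains a ball $O$ such that the smallest field $\cN$ obeyed by $f$ on $\Omega(O)$ has the following properties.
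\begin{enumerate}[(a)]
\item For regular $w\in O$, all relations of degree at most $2$ on $H$ annihilate $\cN|_H$.
\item For $w$ in a residual subset of $O$, all relations on $H$ annihilate $\cN|_H$.
\end{enumerate}
\end{lemma}

\begin{proof}
Only regular $w$ are considered. Let $\mathcal P_d(w)$ be the space of relations of degree $d$. Put $V_d(w,y)=\{P(y):P\in\mathcal P_d(w)\}$, and let $r_d(w)$ be its dimension for general $y\in H$. Note that $V_d\subset V_{d+1}$.

The space $\mathcal P_d(w)$ is cut out by moment equations whose coefficients are Funk transforms of bounded functions. By (F1) and (F2), these coefficients lie in $W^{1,2}$ and are continuous at regular $w$. So $\dim\mathcal P_d$ is upper semicontinuous. Where it is locally constant, $\mathcal P_d(w)$ has a continuous basis of class $W^{1,2}$, and $r_d$ is lower semicontinuous.

The points at which every $\dim\mathcal P_d$ is locally constant form a residual set. Choose $w_0$ in it and $d\ge2$ so that $r=r_d(w_0)$ is largest. Then $r_d=r_{d+1}=r$ near $w_0$.

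Let $P_w$ be a basis element of $\mathcal P_d(w)$. Differentiate its defining equations in $w$ along $y^\perp$, with $y$ fixed. For almost all $w$ and all $v,v'\in H$ we obtain
\[
(v'\cdot y)\,\partial_vP_w-(v\cdot y)\,\partial_{v'}P_w\in\mathcal P_{d+1}(w).
\]
Consider a neighborhood of a flag $(w_0,y_0)$ with $\dim V_d(w_0,y_0)=r$. There $V_d=V_{d+1}$, so $\partial_vP_w(y)\in V_d(w,y)$ for $v\perp y$. Hence $V_d(w,y)$ does not depend on $w\in y^\perp$.

By Lemma \ref{sep} it is a rational family $V(y)$. By rationality and continuity, $V_d(w,\cdot)=V|_H$ for all $w$ in a ball $O$ about $w_0$. The field $\cN=V^\perp$ is obeyed on $\Omega(O)$ and satisfies (a) and (b). By (b) it is the smallest such field.
\end{proof}

A \emph{patch} is a ball $O$ of bad hyperplanes on which Lemma \ref{lip} holds, and Lemma \ref{fields} holds for both $f$ and $g$, with fields $\cN$ and $\cN'$. The union of the patches is dense in the set of bad hyperplanes. By (b), shrinking a patch does not change its fields, and we shall shrink patches freely.

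A patch is \emph{maximal} if its pair $(\cN,\cN')$ is maximal for inclusion among all patches. The fields of any patch are contained in those of a maximal one.

Call a point \emph{stable} if the germs of $f$ and $g$ are constant near it. For a residual set of $w\in O$ the stable points are dense in $H$. By (b) and (F2), the germs at these points then span $\cN$ and $\cN'$.

Fix a patch $O$ and put $\Omega=\Omega(O)$. A foliation $\cF$ is \emph{adapted} if, for almost all $w\in O$,
\begin{equation}\label{adapt}
M(N)y=\gamma(y,N)\,y\qquad\text{for } y\in H,\ N\in\cF(y),
\end{equation}
with a scalar $\gamma(y,N)$. By \eqref{eig}, the equation $y\wedge M(N,\tau)y=0$ consists of relations of degree $2$. So it holds on $\cN|_H$, and $\cN_0$ is adapted.

A sum of adapted foliations is adapted. From now on $\cF$ is the largest one, and $O$ is so small that further shrinking does not enlarge $\cF$. Since $M(w)$ is not scalar, $w\notin\cF(y)$ for general $y\in H$.

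If $x=Ay$ and $v\perp y$, then $\partial_{Av}(A_w^{-1}x)=-Z_vy$. Thus \eqref{adapt} says that $A_w^{-1}x$ stays on a leaf when $w$ moves in $x^\perp$. In particular, a change of sign does not affect $\cF$. For a local first integral $\Phi$,
\begin{equation}\label{transfer}
\Phi'(x)=\Phi(A_w^{-1}x)\ \text{ is locally independent of }w,\qquad \nabla\Phi'(Ay)=A\nabla\Phi(y)+\gamma w .
\end{equation}

\begin{lemma}\label{mult}
Let $P,P'$ be real forms, where $P$ has no real linear factor. Suppose that $A_w$ maps the complex zeros of $P|_H$ onto those of $P'|_H$ for general $w\in O$. Then every real irreducible factor $\Delta$ of $P$ is a first integral of $\cF$.
\end{lemma}

\begin{proof}
We may assume that $\Delta$ is not a multiple of $|y|^2$. Let $e=\deg\Delta\ge2$. By (F5), on a smaller ball we have $\Delta|_H=\lambda(w)\,\Delta'\circ A_w$ for a fixed real irreducible factor $\Delta'$ of $P'$. It suffices to show that $\lambda^2$ is constant. For then $(\Delta^2,\lambda^2\Delta'^2)$ satisfies \eqref{main} with $a=0$, and $\spn(y,\nabla\Delta)$ is adapted.

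The formula $\lambda^2=\cR(\Delta^2)/\cR(\Delta'^2)$ extends $\lambda^2$ to an even rational function that is smooth and positive on the sphere. If $J$ is an $O(n-1)$-invariant of degree $j$, then $J(\Delta^2|_H)$ is a polynomial in $w$ on the sphere. Hence
\begin{equation}\label{inv}
J(\Delta^2|_H)=\lambda^{2j}J(\Delta'^2|_H)
\end{equation}
identically. By (F3), $\Delta^2|_H$ and $\lambda^2\Delta'^2|_H$ are orthogonally equivalent for all real $w$. So $\cR\log(\Delta^2/\Delta'^2)=\log\lambda^2$, and $\log(\Delta^2/\Delta'^2)$ is smooth by (F1).

Suppose that $\Delta$ has a nontrivial real zero. Then $\Delta^2$ divides $\Delta'^2$ as a formal power series at that point, and hence in the local ring. So $\Delta$ divides $\Delta'$, and $\lambda^2$ is constant. The same holds if $\Delta'$ has a nontrivial real zero.

Suppose that neither has one, and that $\lambda^2$ is not constant. By symmetry we may assume that $\lambda^2$ vanishes on an irreducible hypersurface of $\PP^{n-1}$ other than the null quadric. For general $w$ on it, \eqref{inv} shows that (F6) applies to $\Delta|_H$. The weights of the coordinates are symmetric about $0$, so a coordinate of least weight has exponent less than $e/2$ in every monomial. Thus $\Delta|_H$ has multiplicity greater than $e/2$ at the corresponding basis vector $z$, which is null.

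The multiplicity of $\Delta$ itself at $z$ is at most $e/2$, since otherwise $\Delta$ would vanish on the real plane $\spn(z,\bar z)$. So $H$ is one of finitely many components of the tangent cone of $\{\Delta=0\}$ at $z$. But the null zeros of $\Delta$ form a projective set of dimension $n-3$, while $H$ varies in a family of dimension $n-2$. This is a contradiction.
\end{proof}

\begin{lemma}\label{poles}
Let $\varpi(y)=y$. Alternatively, let $\varpi(y)=y\wedge Qy$, where $Q$ is real symmetric with at least three eigenvalues, $\cF(y)=\spn(y,Qy)$, and $A_w$ commutes with $Q_H$ for $w\in O$. Suppose that $\Theta=\varpi\wedge\nabla f$ is rational on $\Omega$. Then the following hold on a smaller patch.
\begin{enumerate}[(a)]
\item $\Theta'=\varpi\wedge\nabla g$ is rational, and on a general $H$ the map $A$ carries the poles of $\Theta$ onto those of $\Theta'$.
\item The real irreducible factors of the denominator of $\Theta$ are first integrals.
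\item If $\varpi=y$, one of these factors is not a multiple of $|y|^2$.
\end{enumerate}
Consequently, $\cF$ has rank at least two on every patch.
\end{lemma}

\begin{proof}
By \eqref{grad} and \eqref{eig}, $\nabla g(Ay)$ is an affine function of $\nabla f(y)$ with coefficients rational in $y\in H$. Its linear part sends $y$ to $Ay$. In the second case it sends $Qy$ to $QAy$, since the pair $(Qy\cdot y,Qy\cdot y)$ satisfies \eqref{main}. So $\Theta'$ is rational by Lemma \ref{sep}.

The projections to $\bigwedge H$ of $\Theta(y)$ and $A^{-1}\Theta'(Ay)$ differ by a polynomial. On a general $H$ this projection loses no poles. Indeed, at a general point $y$ of a polar hypersurface, the leading coefficient is decomposable. It spans a space that contains $y$, has dimension at most three and differs from $y^\perp$. This space does not contain a general $w\perp y$. This proves (a).

Every real hyperplane meets $\Omega$, where $\Theta$ is locally bounded. So the denominator has no real linear factor, and Lemma \ref{mult} gives (b).

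If (c) fails, the differentials of $f_o$ and $g_o$ on $\Omega\cap S^{n-1}$ are closed polynomial forms. So $u_\pm$ agree there with odd polynomials on the sphere. Their top harmonics $P_\pm$ have degrees $d_\pm\ge3$, since $H$ is bad. Let $\Pi$ be the projection onto the harmonics of degree $3$ on $S^{n-1}\cap H$, and put
\[
B(u,u')(w)=\langle\Pi(u|_H),\Pi(u'|_H)\rangle .
\]
By \eqref{main}, $\|\Pi f\|=\|\Pi g\|$. So $B(u_+,u_-)$ vanishes on $O$, and hence identically for these polynomials.

The map $B$ is equivariant. On harmonics of degrees $i,j$ it therefore produces only degrees up to $i+j$. The representation of degree $i+j$ occurs once in the tensor product, so that component is $c_{ij}$ times the harmonic part of the product.

For odd $i,j\ge3$ and real $z$ we have $B((z\cdot y)^i,(z\cdot y)^j)=c\,|z_H|^{i+j}$ with $c>0$. Continuing this identity to null $z$, where $|z_H|^2=-(z\cdot w)^2$, gives $c_{ij}\neq0$. So the prime $|y|^2$ divides $P_+P_-$, which is impossible for nonzero harmonics. This proves (c).

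Finally, either $\cN_0$ has rank at least two, or $y\wedge\nabla f$ is rational on $\Omega$ and (b), (c) apply.
\end{proof}

Let $\mathcal I\subset\PP^{n-1}\times\C^n$ be the closure of $\{([y],N):N\in\cF(y)\}$, and let $\Gamma_N$ be its fiber over $N$. The variety $\mathcal I$ is irreducible, and the section $N\mapsto([N],N)$ meets its smooth locus.

A rational function on $\mathcal I$ that is algebraic over $\C(N)$ is regular along this section, by normality, and so belongs to $\C(N)$. Hence a general $\Gamma_N$ is irreducible. It contains $[N]$ and has dimension $\operatorname{rank}\cF-1$. Its span $\Sigma_N\subset\C^n$ depends rationally on $N$, and we assume that it is regular on $O$.

\begin{lemma}\label{dich}
On a smaller patch, $A_w$ preserves $\Sigma_w\cap H$ and one of the following holds.
\begin{itemize}
\item[(S)] $A_w=\varepsilon I$ on $\Sigma_w\cap H$, with a fixed sign $\varepsilon$. If $\varepsilon=1$ and $w$ is typical, then $\gamma=0$ in \eqref{adapt}, and $Z_vy\perp\cF(y)$ for all $v\in H$ and general $y\in\C^n$.
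\item[(C)] $A_w$ is not scalar on $\Sigma_w\cap H$, the rank of $\cF$ is two, and a general $\Gamma_N$ is a rational normal curve of degree $m\ge2$.
\end{itemize}
\end{lemma}

\begin{proof}
Let $w$ be typical and $N$ general. By \eqref{adapt}, the points of $\Gamma_N\cap H$ are eigenvectors of $M(N)$. By (F5) they span $\Sigma_N\cap H$. Letting $N\to w$, we see that $A$ preserves $\Sigma_w\cap H$. By continuity we may assume that $A$ is scalar on this real space for all $w\in O$, or for none.

In the second case $M(N)$ has at least two eigenvalues on $\Gamma_N\cap H$. So this set is reducible, and $\Gamma_N$ is a curve by (F5). A nonscalar operator on $\C^m$ cannot have $m+1$ eigenvectors in general position. Hence $\deg\Gamma_N=\dim(\Sigma_N\cap H)$, which is (C).

In the first case let $\varepsilon=1$. The map $\mathcal I|_H\to\C^n$ is dominant. The minimal polynomial $t^j+\sigma_1(N)t^{j-1}+\dots+\sigma_j(N)$ of $\gamma$ over $\C(N)$ divides $\det(t-M(N))$, so $\sigma_i$ is a form of degree $i$.

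Its roots are eigenvalues of $M(N)$ on $\Sigma_N\cap H$, and this operator vanishes at $N=w$. So the roots are $O(\|N-w\|)$, and $\sigma_i$ vanishes to order $i$ at $w$. Hence $\sigma_i$ depends only on $N_H$.

Since $w\notin\cF(y)$, the map $(y,N)\mapsto(y,N_H)$ is birational on $\mathcal I|_H$. Its image again has the diagonal section, so $\gamma\in\C(N_H)$. On that section $\gamma(y,y)=0$, whence $\gamma=0$.

Thus $N\cdot Z_vy=0$ for $y\in\Sigma_N\cap H$. This also holds for $y=N$, hence on $\Sigma_N$, and in particular on $\Gamma_N$.
\end{proof}

\begin{lemma}\label{noS}
Case (S) does not occur on a maximal patch. Hence the fields of every patch have rank at most three.
\end{lemma}

\begin{proof}
The second assertion follows from the first, applied to $f$ and to $g$. Suppose that (S) holds on a maximal patch. By a change of sign, $\varepsilon=1$.

\emph{Step 1: a group.} Let $\fg=\{\xi\in\mathfrak{so}(n):\xi y\perp\cF(y)\text{ for general }y\}$. This is a Lie algebra containing all $Z_v$. Let $G$ be the corresponding connected group.

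Since $A^{-1}dA$ takes values in $\fg$, the algebra $\fg'=A_w\fg A_w^{-1}$ does not depend on $w$. Since $(I-A)H\subset\fg w$, we have $\fg w\ne0$ and $\fg'w=A\fg w=\fg w$ for typical $w$. Thus $\fg'=\fg$.

If $P$ is a $G$-invariant polynomial, then $P\circ A_w^{-1}$ does not depend on $w$. It agrees with $P$ at each $w\in O$, so it equals $P$. Therefore the closed group $G^+$ generated by $G$ and the maps $A_w$ normalizes $\fg$ and has the same orbits as $\overline G$. It is not transitive on the sphere. Otherwise, the sphere being simply connected, the commutator subgroup of $\overline G$ would be transitive, and this subgroup lies in $G$.

For $\xi\in\fg$ the function $\xi f$ is rational on $\Omega$, because $\cN_0\subset\cF$. Since $\gamma=0$ on $\cF$ and $A$ normalizes $\fg$, \eqref{grad} shows that $\xi g$ is rational on typical hyperplanes. By Lemma \ref{sep}, it is rational on $\Omega$ for a smaller patch. These functions are homogeneous of degree one, hence odd. So $\xi u_\pm=\xi f\pm\xi g$.

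\emph{Step 2: $\psi=\xi u_-$ is linear.} We may assume that $O$ consists of principal points of $G^+$. Let $T_w$ be the stabilizer of $w$. On $H$ we have $u_-(y)=g(Ay)-g(y)+a\cdot y$, and $A\in T_w$. Hence
\begin{equation}\label{avg}
\text{the $T_w$-average of $u_-$ is linear on $w^\perp$, for } w\in O.
\end{equation}

Fix a general $w\in O$. Let $E$ be a plane spanned by $w$ and another normal vector to its orbit. Then $T=T_w$ fixes $E$ pointwise, $T_{w'}=T$ for $w'\in E$ near $w$, and $\fg E\perp E$.

Let $\rho\in G$ be near $I$, and apply \eqref{avg} to the points $\rho w'$. We see that the $T$-average of $u_-\circ\rho$ has the form
\begin{equation}\label{ridge}
x+z\mapsto\varphi(x)+\alpha\cdot z,
\end{equation}
where $z\in E^\perp$, $x\in E$ is nearly orthogonal to $w$, and $\alpha$ is a constant vector.

Let $\mathcal C=\sum\xi_i^2$ for an orthonormal basis of $\fg$. It commutes with $T$. Differentiating in $\rho$ shows that the $T$-average $\Psi$ of $\psi$, and also $\mathcal C\Psi$, have the form \eqref{ridge} near a general such $x$.

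The function $\varphi$ belonging to $\Psi$ is homogeneous of degree one. So $D^2\varphi(x)=\kappa\,w'\otimes w'$, where $w'\in E$ and $w'\perp x$. The part of $\mathcal C\Psi$ that is quadratic in $z$ is $\kappa\sum(\xi_iw'\cdot z)^2$. It must vanish, and $0\ne\fg w'\subset E^\perp$, so $\kappa=0$. Thus $\Psi$ is linear near $x$. As $T$ fixes $E$, the function $\psi$ is linear on $E$, and its Laplacian in $\R^n$ vanishes on $E$.

By rationality, $\psi$ is harmonic, and it is linear on every such plane through a general real point. Each of these planes meets $\Omega$ in a sector whose angle is bounded below, and $\psi$ is bounded on $\Omega\cap S^{n-1}$. So $\psi$ is bounded on the sphere. Its poles have codimension at least two and are therefore removable. An entire harmonic function that is homogeneous of degree one is linear.

\emph{Step 3: propagation along orbits.} Let $W$ be the open set of hyperplanes $H$ such that
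\begin{enumerate}[(i)]
\item the germs at the stable points of $H$ span fields containing $\cN$ and $\cN'$;
\item $u_-$ is not linear on $H$;
\item if $\xi u_+$ is linear for all $\xi\in\fg$, then $u_+$ is not linear on $H$.
\end{enumerate}
The set $W$ meets $O$. If some $\xi u_+$ is not linear, then $u_+$ is nowhere locally linear on $\Omega$, so it is linear only on a nowhere dense set of hyperplanes. In either case the bad hyperplanes are dense in $W$. By maximality, every patch in $W$ has the fields $\cN,\cN'$. So $f$ and $g$ obey these fields on $\Omega(W)$, and $\xi f$, $\xi g$ are given there by the same rational functions as on $\Omega$.

We claim that $W$ is $G$-invariant. Let $\rho_t=\exp t\xi$. Let $D$ be a small closed ball with $\rho_tD\subset W$ for $0\le t<t_1$, and let $w\in D$. It suffices to show that $\rho_{t_1}w\in W$, and we may assume $\xi w\ne0$.

For $y\in\Omega(\operatorname{int}D)$, the arc $\rho_ty$, $0\le t\le t_1$, lies in $\Omega(W)$. Such points $y$ are dense in $H$. If $\xi u_\pm$ is linear, then so is $u_\pm\circ\rho_{t_1}-u_\pm$ on $H$. Thus (ii) and (iii) persist.

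For almost all $y\in H$ the arc avoids the poles of $\xi f$ and $\xi g$, which have codimension at least two in $\Omega(W)$. Near such $y$,
\[
f\circ\rho_t=f+\int_0^t(\xi f)\circ\rho_s\,ds,
\]
so $\nabla f(\rho_ty)$ is real analytic in $t$. If $y$ is also stable, a field is therefore obeyed near $y$ if and only if it is obeyed near $\rho_{t_1}y$. The same holds for $g$ and for points near $y$. So (i) persists, and the claim is proved.

Now $u_-\circ\rho-u_-$ is linear on $\Omega(W)$ for $\rho\in G$, and hence for $\rho\in\overline G$. Averaging, we see that on $\Omega(W)$ the function $u_-$ is a linear function plus a $G^+$-invariant one. By \eqref{avg}, it is linear on the hyperplanes in $W\cap O$. This contradicts (ii).
\end{proof}

\begin{lemma}\label{gauss}
Suppose that $\cF$ has rank two and that $f$ obeys $\cN$ on all of $\R^n\setminus\{0\}$. Then the second fundamental form of the leaves in the sphere is nondegenerate at a general point.
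\end{lemma}

\begin{proof}
Suppose not. Choose a nonzero real rational vector field in its kernel, and let $C_y$ be the great circle tangent to this vector field at $y$. By (F7) and analyticity, $C_y$ is tangent to the leaves, with constant normal $\nu=\nu(y)$, wherever $\cF$ is defined.

We first show that every Lipschitz first integral $\varphi$ on $S^{n-1}$ is constant. It is constant on each $C_y$. Move $y$ in the direction $\nu$, and follow it by rotations carrying $C_y$ to the corresponding circles. Let $\xi\in\mathfrak{so}(n)$ be their initial velocity, so that $\xi y=\nu$.

For almost all $y$ and almost all $x\in C_y$, we have $\nabla\varphi(x)\cdot\xi x=\nabla\varphi(y)\cdot\nu$. The left side is a bounded multiple of $\nu\cdot\xi x$, which vanishes somewhere on $C_y$. So $\nabla\varphi=0$ almost everywhere.

In particular $f_e$ is constant on the sphere, since $\nabla f(y)-\nabla f(-y)\in\cF(y)$. Likewise, every form that is a first integral is constant on the sphere.

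Let $(N_1,1)$ be a real rational section of $\cN$, and put $\eta=N_1(x)\cdot dx$. On the leaves $\eta=df$, so $\eta$ is closed on them. It changes sign under $x\mapsto-x$. Hence its residues on the complex conic $C_y$ vanish at infinity, and the others occur in pairs $\pm r_i$ at antipodal points $\pm z_i$. Integrating from $y$ to $-y$ by partial fractions gives, on a dense open subset of the sphere,
\[
-2f_o(y)=R(y)+\sum r_i(y)\log b_i(y).
\]
Here $R$ is rational, $r_i$ and $z_i$ are algebraic in $y$, and $b_i$ is a cross-ratio of $y,-y,z_i,-z_i$.

If all $r_i$ are constant, then $dR+\sum r_i\,db_i/b_i$ is symmetric in the poles, hence rational. So $y\wedge\nabla f$ is rational. Lemma \ref{poles} then gives a form that is a nonconstant first integral on the sphere, a contradiction.

So some $r_i$ is not constant. As $y$ moves in a leaf, the pullback of $\eta$ to the family of conics $C_y$ is closed. Hence $r_i$ is constant along the leaves. The coefficients of its minimal polynomial provide a nonconstant real rational first integral $P_1/P_2$ of degree zero, in lowest terms.

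By \eqref{transfer} and Lemma \ref{sep}, it equals $(P_1'/P_2')\circ A$ on $H$, for fixed coprime forms $P_1',P_2'$. So Lemma \ref{mult} applies to $P_1^2+t^2P_2^2$ and $P_1'^2+t^2P_2'^2$ for real $t\ne0$. For general $t$ we again get a form that is a nonconstant first integral on the sphere.
\end{proof}

\begin{lemma}\label{quad}
Suppose that (C) and the conclusion of Lemma \ref{gauss} hold. Then $\cF(y)=\spn(y,Qy)$ for a real symmetric matrix $Q$ with at least three eigenvalues. On a smaller patch, $A_w$ commutes with $Q_H$.
\end{lemma}

\begin{proof}
We compute the degree of $\cF$ on one well chosen projective line.

\emph{Step 1: $A$ preserves $\cF$.} Put $\alpha(y,N)=(Ay,AN+\gamma(y,N)w)$. By \eqref{transfer} and Lemma \ref{sep}, there is a rational family of planes $\cF'$ with $\alpha(\cF|_H)=\cF'|_H$ for typical $w$.

The map sending $y$ to the normal of its leaf is dominant, since the second fundamental form is nondegenerate. So a typical $H$ contains a general complex unit vector $y_0$ with $\cF(y_0)=\spn(y_0,w)$. By \eqref{eig} and \eqref{adapt}, $y_0$ is an eigenvector of $A$. It is not null, so $\alpha(y_0,w)=\pm(y_0,w)$. Thus $\cF'(y_0)=\cF(y_0)$, and $\cF'=\cF$.

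Fix $w$ and $y_0$. By a change of sign, $Ay_0=y_0$.

\emph{Step 2: splitting the equation.} Identify $\cF|_H$ birationally with the set of pairs $(y,N_H)$, on which $\alpha$ acts as $A$. Let $c=N_w$. Let $\mathcal W$ be the space of functions $N_H\cdot By$ with $B\in\mathfrak{so}(H)$. Equation \eqref{adapt} reads
\begin{equation}\label{cc}
N_H\cdot Z_vy=(v\cdot y)\,c\circ\alpha-(Av\cdot y)\,c .
\end{equation}
So $(\ell c)\circ\alpha-\ell c\in\mathcal W$ for every linear form $\ell(y)$.

It follows that the functions $c\circ\alpha^j$ span a finite dimensional space. The Zariski closure of the powers of $A$ is a diagonalizable group and acts on this space. Thus $c=\sum c_\chi$, where $c_\chi\circ\alpha=\chi c_\chi$ and each $c_\chi$ is a combination of the $c\circ\alpha^j$. Separating eigenvalues gives
\begin{equation}\label{split}
(v\cdot y)\,c_\chi=N_H\cdot By\qquad\text{whenever }Av=\psi v,\ \psi\ne\chi,
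\end{equation}
for some $B\in\mathfrak{so}(H)$ with $A^{-1}BA=(\chi/\psi)B$. At the fixed point $(y_0,w)$ we have $c_1=1$, and $c_\chi=0$ for $\chi\ne1$.

\emph{Step 3: a second point.} Near $y_0$ in $H$, let $N(y)\in\cF(y)$ be defined by $N\perp y$ and $c_1=1$. This section is $\alpha$-equivariant, and through it we regard $c_\chi$ as a function of $y$. Write $N=h\nabla\Phi$, where $\Phi$ is a local first integral of degree zero and $h(y_0)=1$.

Let $T=H\cap y_0^\perp$. Then $N_H(y_0+z)=Sz+O(\|z\|^2)$ for $z\in T$, where $S$ is the Hessian of $\Phi$ on $T$. The operator $S$ is symmetric and invertible, and it commutes with $A$. It is diagonalizable, because this is so at real points and $y_0$ is general.

The form $\eta=N_H\cdot dy$ is $A$-invariant, and $d\eta=d\log h\wedge\eta$. Comparing terms of lowest order on $y_0+T$, where $\dim T\ge2$, shows that $\nabla_Th(y_0)$ is $A$-invariant. The curve $\Gamma_w$ is transversal to $H$ at $y_0$, with tangent vector $w+t$, where $t\in T$ and
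\[
St=-\nabla_T\,\partial_w\Phi=\nabla_Th-\sum_{\chi\ne1}\nabla_Tc_\chi .
\]

We claim that $At\ne t$. Let $\Sigma_+$ be the fixed space of $A$ in $\Sigma_w\cap H$. By (C), its dimension $m_+$ is less than $m$. It is the limit, as $N\to w$, of the span of those $m_+$ points of $\Gamma_N\cap H$ whose eigenvalues tend to $0$. So $\Sigma_+$ is the span of a divisor $D_+\le\Gamma_w\cap H$ of degree $m_+$.

By (F5), $\Sigma_+\oplus\C w$ cuts out exactly $D_++[w]$ on $\Gamma_w$. The point $y_0$ has multiplicity one in this divisor. So $w+t\notin\Sigma_+\oplus\C w$, which proves the claim.

Consequently there are $\chi\ne1$ and a common eigenvector $e\in T$ of $A$ and $S$ with $dc_\chi(e)\ne0$ at $y_0$. Then $Ae=\chi e$. Write $Se=\kappa e$.

Let $v\in T$ with $Av=\psi v$ and $\psi\ne\chi$. The linear terms of \eqref{split} at $y_0$ give $By_0=0$. The quadratic terms then give $(v\cdot z)\,dc_\chi(z)=Sz\cdot Bz$. Putting $z=e$, and then polarizing, we get
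\begin{equation}\label{Be}
v\cdot e=0,\qquad(S-\kappa)Be=dc_\chi(e)\,v .
\end{equation}
The eigenspaces of $A$ for $\chi$ and $\chi^{-1}$ are dual to each other, so the first equation forces $\chi=-1$. The joint eigenspace containing $e$ is then nondegenerate, and we may choose $|e|^2=1$.

\emph{Step 4: the degree.} Let $E=\spn(y_0,e)$, $x_0=y_0\cdot y$ and $x_1=e\cdot y$. Take a basis of $H\cap E^\perp$ consisting of eigenvectors $v$ of $A$. Let $B_v$ be given by \eqref{split}, with $\chi=-1$ if $Av\ne-v$, and with $\chi=1$ if $Av=-v$.

In the first case $B_vy_0=0$. By \eqref{Be}, the vectors $B_ve$ span all the eigenspaces of $A|_T$ with eigenvalue different from $-1$. In the second case $B_vy_0=S^{-1}v$, while $B_ve$ lies in $T$ and is fixed by $A$. So the vectors $B_vy$ form a basis of $H\cap E^\perp$ at each $y\in E$ with $x_0x_1\ne0$.

By \eqref{split}, $x_0c_{-1}$ and $x_1c_1$ belong to $\mathcal W$. Use this to eliminate $c_{\pm1}$ from the equations \eqref{split} for the $B_v$. We get $n-3$ linear equations for $N_H$ that are regular and independent in a neighborhood of such a point $y$ in $H$. Their solution space at $y$ is $E$.

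Next, \eqref{cc} expresses $c$ regularly through $N_H$, because $y$ and $A^{-1}y$ are independent. Hence $\cF|_H$ is regular at $y$.

For $y\in E$ take $N_H=x_0e-x_1y_0$. Equation \eqref{cc} with $v=y_0$ and with $v=e$ gives
\[
x_0(c\circ\alpha-c)=\beta_0|y|^2,\qquad x_1(c\circ\alpha+c)=\beta_1|y|^2
\]
with constants $\beta_0,\beta_1$. Here $\beta_0\ne0$, as $dc_{-1}(e)\ne0$. So on $E$ the plane $\cF(y)$ is given by the bivector
\begin{equation}\label{pl}
2x_0x_1\,y_0\wedge e+(\beta_1x_0-\beta_0x_1)\,y\wedge w .
\end{equation}

As $y\to e$, this plane tends to $\spn(e,w)$. The part of the closed graph of $\cF$ lying over its indeterminacy locus has dimension at most $n-2$. The pair $(e,\spn(e,w))$ determines $[w]$, which is general in $\PP^{n-1}$. So $\cF$ is regular at $e$, and $\cF(e)=\spn(e,w)$. It is also regular at the general point $y_0$.

Let $\varpi$ be a real polynomial bivector defining $\cF$, with coprime coordinates. They remain coprime on the general hyperplane $H$. We have shown that $\varpi$ has no zero on $E\setminus\{0\}$, so $\deg\varpi\le2$ by \eqref{pl}.

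Since $y\wedge\varpi=0$, exactness of the Koszul complex gives $\varpi=y\wedge p$ with $p$ constant, or $\varpi=y\wedge Qy$. In the first case $\Gamma_N$ would be a line. So the second holds.

\emph{Step 5: the matrix.} By integrability, the skew part of $Q$ vanishes on $\cF(y_0)^\perp=H\cap y_0^\perp$ and on $\cF(e)^\perp=H\cap e^\perp$. Also $Qy_0\cdot e=Qe\cdot y_0=0$. So the skew part vanishes on the general hyperplane $H$, and $Q$ is symmetric.

The curve $\Gamma_N$ is parametrized by $(Q-t)^{-1}N$, so $Q$ has $m+1\ge3$ eigenvalues. Since $n\ge4$, $Q_H$ also has at least three.

Now $A$ preserves the family $\spn(y,Q_Hy)$, so $A^{-1}Q_HA=sQ_H+s'I$ with constants $s,s'$. The vectors $y_0$ and $e$ are eigenvectors of both $A$ and $Q_H$. As distinct points of $\Gamma_w\cap H$, they have distinct eigenvalues for $Q_H$. Hence $s=1$ and $s'=0$. By continuity this holds on the whole patch.
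\end{proof}

Let $Q$ be real symmetric with at least three eigenvalues, $q(y)=Qy\cdot y$ and $\varpi=y\wedge Qy$. By the \emph{pencil} we mean the span of $q$ and $|y|^2$. We need two observations, which hold in dimension three as well.
\begin{itemize}
\item[(Q1)] If $p$ is a constant vector and $\varpi\wedge p\equiv0$, then $p=0$.
\item[(Q2)] Let $D$ be a component of a quadric of the pencil. Let $h$ be a homogeneous rational function of odd degree with no pole along $D$. If $\varpi\wedge\nabla h=0$ on $D$, then $h=0$ on $D$.
\end{itemize}
In (Q1), $p$ lies in the sum of any two eigenspaces, so it is zero. In (Q2), if $\Delta$ is another member of the pencil, then $h^2$ is a constant multiple of an odd power of $\Delta$ on $D$. The two quadrics meet transversally wherever $\varpi\ne0$. So $\Delta|_D$ has a simple zero along a divisor, and the constant is zero.

\begin{lemma}\label{trans}
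In the situation of Lemma \ref{quad}, there are vectors $p,p'$ such that $\nabla f-p$ and $\nabla g-p'$ lie in $\cF$ almost everywhere on $\Omega$, for a smaller patch.
\end{lemma}

\begin{proof}
Since $\cN_0\subset\cF$, the trivector $\Theta=\varpi\wedge\nabla f$ is rational on $\Omega$, of degree two. By Lemma \ref{poles}, its poles lie on quadrics of the pencil. We first show that there are none.

Let $w$ be typical. Then $J=\Sigma_w$ is the span of the components of $w$ in the eigenspaces of $Q$. For $w'\in J$ near $w$ we have $\Sigma_{w'}=J$, so $Z_vJ\subset J$ for $v\in J\cap H$.

The space $J\cap H$ has an orthonormal basis $v_1,\dots,v_m$ of eigenvectors of $Q_H$, with simple eigenvalues $t_l$ and with $a_l=Qv_l\cdot w\ne0$. Thus $Av_l=\varepsilon_lv_l$ with $\varepsilon_l=\pm1$. By (C), $\varepsilon_i\ne\varepsilon_j$ for some $i,j$. For $y=\sum x_lv_l$ and $N=Qy$, \eqref{cc} becomes
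\[
\sum_{r<s}(t_r-t_s)(v_r\cdot Z_{v_l}v_s)\,x_rx_s=x_l\sum_r(\varepsilon_r-\varepsilon_l)a_rx_r .
\]

Let $y=x_iv_i+x_jv_j$ with $x_ix_j\ne0$. Comparing coefficients shows that $Z_{v_l}y$ is a nonzero multiple of $v_l$ for $l\ne i,j$. For $0\ne v\in\spn(v_i,v_j)\cap y^\perp$, the vector $Z_vy$ has a nonzero component along $w$. So the vectors $Z_vy$, $v\in J\cap H\cap y^\perp$, span $J\cap\cF(y)^\perp$.

The derivatives of $f$ along these vectors are $-b_v\cdot y$. Hence the rational trivector $\Theta_J=\varpi\wedge\nabla(f|_J)$, restricted to $J\cap H$, is regular at $y$. It is also regular at $v_i$ and $v_j$, which are general points. A polar hypersurface would meet the projective line through them. So $\Theta_J$ is a quadratic polynomial for general $J$.

Let $\xi\in\mathfrak{so}(n)$ commute with $Q$. Then $\psi=\xi f$ is rational of degree one, and its poles are among those of $\Theta$. Apply the last conclusion to $e^{t\xi}J$ and differentiate at $t=0$. This shows that $\varpi\wedge\nabla(\psi|_J)$ is a polynomial.

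Suppose that $\psi=h/\Delta^j$ has a pole of order $j\ge1$ along a component $D$ of a quadric $\{\Delta=0\}$ of the pencil. Then $h$ has odd degree, and $\varpi\wedge\nabla(h|_J)=0$ on $D\cap J$. By (Q2), $h=0$ on $D\cap J$ for general $J$, a contradiction. So $\psi$ has no poles.

At a general point $y$ of any such $D$, the vectors $\xi y$ span the orthogonal complement of the space $J$ through $y$. Therefore $\Theta$ has no poles. By Lemma \ref{poles}(a), neither does $\Theta'$.

It remains to divide the quadratic trivector $\Theta$ by $\varpi$. Take an orthonormal basis with $Qe_i=\lambda_ie_i$, and put $\hat e_i=y_ie_i$. Then $y=\sum\hat e_i$ and $Qy=\sum\lambda_i\hat e_i$. Write
\[
\Theta=\sum_\kappa y^\kappa\theta_\kappa,\qquad \kappa_i\ge-1,\quad\sum\kappa_i=-1,
\]
where $\theta_\kappa$ has constant coefficients in the basis $(\hat e_i)$.

Each $\theta_\kappa$ is divisible by $y$, by $Qy$, and by every $\hat e_i$ with $\kappa_i=-1$. If $\theta_\kappa\ne0$, these vectors span at most three dimensions. Since $n\ge4$, $\kappa$ has at most two negative entries.

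A term with one negative entry is a multiple of $\varpi\wedge e_i$. Two negative entries $i,j$ require the numbers $\lambda_l$, $l\ne i,j$, to be equal. This can happen for only one pair $\{i,j\}$. Thus
\[
\Theta=\varpi\wedge p+\ell(y)\,y\wedge e_i\wedge e_j,
\]
where the last term occurs only in that case, and $\ell$ is a linear form in the other variables. In that case $\varpi$ vanishes on $\{y_i=y_j=0\}$. This subspace meets $\Omega$, where $\|\Theta\|\le\mathrm{const}\,\|\varpi\|$. So $\ell=0$. The same argument applies to $\Theta'$.
\end{proof}

\subsection{Proof of Proposition \ref{prop}}

We first find a patch whose field for $f$, or for $g$, is obeyed everywhere. Suppose there is none.

Then no bad plane contains stable points whose germs for $f$, or for $g$, span a field of rank at least three. Otherwise, the hyperplanes containing nearby planes would form an open set covering $\R^n$. By Lemma \ref{noS}, all patches in this set would have that field, and it would be obeyed everywhere.

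By Lemma \ref{bad}, there is a bad plane $E$ through a stable point $y$. By the previous paragraph, $f$ and $g$ obey fields of rank two on a neighborhood of $E\setminus\{0\}$. So the spherical gradients of $u_\pm$ are rational there. Since $E$ is bad, neither function is linear on any open set near $y$.

Hence the bad planes are dense among the planes passing near $y$. Applying the previous paragraph again, we see that all stable germs of $f$ equal its germ at $y$. So $f$ obeys a field of rank two everywhere, and this is the field of every patch. This is a contradiction.

By symmetry, we may thus take a maximal patch whose field $\cN$ is obeyed by $f$ everywhere. Lemmata \ref{noS}--\ref{trans} apply to it. After subtracting a linear function from $f$,
\[
\nabla f(y)\in\cF(y)=\spn(y,Qy)\qquad\text{almost everywhere in }\R^n .
\]

We claim that the field of $f$ on \emph{every} patch is $\cF\oplus\C$. If it had rank two, then $y\wedge\nabla f=\beta\varpi$ on $\Omega$, with $\beta$ rational of degree $-1$. Since $df$ is closed, $\varpi\wedge\nabla\beta=0$, and $\beta=0$ by (Q2). Then $f_o=0$ on $H$ and $g_o$ is linear on $H$, although $H$ is bad. This proves the claim.

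So Lemmata \ref{noS}--\ref{trans} apply to every maximal patch, with the same $\cF$. Hence on the cone of every patch we have $\nabla g-p'\in\cF$ for some $p'$. Any two such cones overlap, so $p'$ is always the same, by (Q1). The cones have a dense union, by Lemma \ref{bad}.

After subtracting a linear function from $g$, we therefore have $\nabla g\in\cF$ almost everywhere. The claim now holds for $g$ too, so all patches are maximal.

For a dense set of bad hyperplanes, $A$ thus commutes with $Q_H$, and $Q_H$ has at least three eigenvalues. For these, \eqref{main} gives $a\in\spn(y,Q_Hy)$ for almost all $y\in H$, so $a=0$ by (Q1). By compactness, on every bad hyperplane
\begin{equation}\label{last}
f=g\circ A\qquad\text{for some }A\in O(H)\text{ commuting with }Q_H .
\end{equation}

Let $\lambda_1\ge\dots\ge\lambda_n$ be the eigenvalues of $Q$, with orthonormal eigenvectors $e_i$. The functions $f$ and $g$ are constant on the components of the level sets of $q$ on the sphere. The level sets are connected outside the zones
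\[
U_1=\{q>\lambda_2\},\qquad U_n=\{q<\lambda_{n-1}\}.
\]
In these zones they have two components, distinguished by $\sgn y_1$ and $\sgn y_n$ respectively. So $f$ and $g$ are even, and hence equal, outside $U_1\cup U_n$.

If $U_1\ne\emptyset$, apply \eqref{last} to a bad hyperplane containing $e_1$. Then $Ae_1=\varepsilon_1e_1$ with $\varepsilon_1=\pm1$. This hyperplane meets every component of every level set in $U_1$, so $g_o=\varepsilon_1f_o$ on $U_1$. Likewise $g_o=\varepsilon_nf_o$ on $U_n$.

Since $u_\pm\not\equiv0$, the function $f_o$ is not identically zero on either zone, and $\varepsilon_1=-\varepsilon_n$. Replacing $Q$ by $-Q$ if necessary, we obtain a quadratic pair. \qed

\section{Proofs of Theorem \ref{t1} and Corollaries \ref{c1} and \ref{c2}}\label{s4}

\noindent{\bf Proof of Theorem \ref{t1}.} The support function of $K|H$ is the restriction of that of $K$. So for $k=n-1$ the necessity is Proposition \ref{prop}. In both (i) and (ii) the bodies are congruent.

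If $k<n-1$, apply this inside each $(k+1)$ dimensional subspace. It follows that the $(k+1)$ dimensional projections of $K$ and $L$ are congruent. By induction we reach $k=n-1$.

Conversely, (i) is clearly sufficient. For (ii) we follow Zhang \cite{Zh}. Given $H$, choose orthonormal principal axes $v_1,\dots,v_k$ of $q|_H$, in decreasing order of eigenvalues.

The set $\{q>\lambda_2\}\cap H$ on the sphere is empty or has two components, containing $\pm v_1$, on which $y_1$ has opposite signs. The same is true of $\{q<\lambda_{n-1}\}\cap H$, with $\pm v_k$ and $y_n$. Hence the reflection in $v_1^\perp$ carries $f|_H$ to $g|_H$. The reflection in $v_2^\perp$ preserves $f|_H$, since $k\ge3$. The product of the two reflections is a direct congruence. \qed

\medskip

\noindent{\bf Proof of Corollary \ref{c1}.} The reflection in $e_1^\perp$ interchanges the two functions of a quadratic pair. \qed

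\medskip

\noindent{\bf Proof of Corollary \ref{c2}.} In case (ii), a translate of $K$ is symmetric in $e_2^\perp$, and we have just seen that each projection has a hyperplane of symmetry.

Moreover, $f_o$ is even in $y_n$ on $\{q>\lambda_2\}$. If it were real analytic, it would be even in $y_n$ everywhere, and $F_n$ would vanish. So each of the three hypotheses excludes (ii). \qed

\section{Proof of Theorem \ref{t2}}\label{s5}

Let $f=1/\rho_K$ and $g=1/\rho_L$, where $\rho_K,\rho_L$ are the radial functions. These are the support functions of the polar bodies. They form a quadratic pair exactly when $\rho_K$ and $\rho_L$ do. The sufficiency was proved in Section \ref{s4}.

For the necessity we use the standard device of applying Funk's theorem also to the squares of the functions (see \cite{R,ACR2}). In each $(k+1)$ dimensional subspace it gives $f_e=g_e$ and $(f^2)_e=(g^2)_e$. Hence $u_+u_-=0$.

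If one of $u_\pm$ is linear, then either it vanishes or the other one does, so $L=\pm K$. Otherwise Theorem \ref{t1} gives $u_\pm=\varphi_\pm+\ell_\pm$, where $\ell_\pm$ are linear and $\varphi_\pm$ are the two odd terms of Definition \ref{d1}, doubled.

On the zone carrying $\varphi_+$ we have $(\varphi_++\ell_+)\ell_-=0$. If $\ell_-\ne0$, then $\ell_+=-\varphi_+$ is locally a function of $q$ there. By (Q1) both vanish, which is impossible. So $\ell_-=0$, and likewise $\ell_+=0$. Thus $f$ and $g$ form a quadratic pair. \qed

\end{document}
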